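\documentclass[11pt,oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title{The simplex has maximal volume among all centered convex bodies of given lattice depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^{n}$ be a convex body with barycenter at the origin. We show that every closed half-space bounded by a hyperplane through the origin contains at least $n!\Vol(K)/(n+1)^{n}$ interior lattice points of $K$. The bound is attained in every dimension and for every value of the count. It contains the recently proved volume conjecture of Ehrhart, but assumes nothing about the lattice points on the other side of the hyperplane. We also give a sharp version in which the origin is an arbitrary interior point. The only analytic input is Berndtsson's subharmonicity theorem for Bergman spaces.
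\end{abstract}

\maketitle

Let $K\subset\R^{n}$ be a convex body, and call it \emph{centered} if its barycenter is $0$. Ehrhart \cite{e} conjectured that a centered body with no interior lattice point other than $0$ satisfies
\begin{equation}
\Vol(K)\leq(n+1)^{n}/n!.\label{eq:ehrhart}
\end{equation}
For the polytope of a toric K\"ahler-Einstein Fano manifold $X$ this says that $c_{1}(X)^{n}\leq(n+1)^{n}$, which was proved by Berman and Berndtsson \cite{bb,bb2}. Fujita \cite{f} extended that bound to all K\"ahler-Einstein Fano manifolds. Ehrhart's conjecture itself was proved by OpenAI in 2026 \cite{o}, and the equality case was settled by Liu \cite{l}.

The model for \eqref{eq:ehrhart} is Minkowski's first theorem, which says much more about a large symmetric body. Its lattice points come in opposite pairs, and by van der Corput's theorem \cite{vdc} the number of pairs grows linearly with the volume. So there are many lattice points \emph{on each side} of any hyperplane through the origin. Without symmetry, \eqref{eq:ehrhart} provides a single nonzero lattice point and does not say where it is.

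The purpose of this note is to show that the full phenomenon survives, with Ehrhart's constant. For a convex set $K$ with $0$ in its interior, define the \emph{lattice depth}
\[
d(K):=\min_{\eta\in\R^{n}\setminus\{0\}}\#\{y\in\Z^{n}\cap\inte K:\ \langle\eta,y\rangle\leq0\}.
\]
This is Tukey's half-space depth of the origin among the interior lattice points. The origin itself is counted, so $d(K)\geq1$.

\begin{thm}\label{thm:main}
Every centered convex body $K\subset\R^{n}$ satisfies
\[
\Vol(K)\leq d(K)\,\frac{(n+1)^{n}}{n!}.
\]
For all $n,d\geq1$ there is a centered simplex of lattice depth $d$ for which equality holds.
\end{thm}

Already the case $d(K)=1$ is stronger than \eqref{eq:ehrhart}, since it allows any number of lattice points in an open half-space.

\begin{cor}\label{cor:hull}
Let $K\subset\R^{n}$ be a centered convex body.
\begin{enumerate}
\item If $\Vol(K)>(n+1)^{n}/n!$, then the origin is a convex combination of nonzero interior lattice points of $K$.
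\item If $K$ has $G$ interior lattice points, then $\Vol(K)\leq\frac{G+1}{2}\cdot\frac{(n+1)^{n}}{n!}$.
\end{enumerate}
\end{cor}

In toric terms, let $L$ be an ample line bundle on a toric variety $X$ whose polytope is centered. Theorem \ref{thm:main} then bounds $L^{n}$ by $(n+1)^{n}$ times the dimension of the part of $H^{0}(X,K_{X}+L)$ with weights in any given closed half-space.

The classical approach to such statements goes through the symmetric part of $K$. Van der Corput's theorem gives $d(K)\geq2^{-n}\Vol(K\cap-K)$. By Milman and Pajor \cite{mp}, $\Vol(K\cap-K)\geq2^{-n}\Vol(K)$, so that $\Vol(K)\leq4^{n}d(K)$. The number $4$ can be lowered to $4-c$ for an absolute constant $c>0$ by combining \cite{chmt} with the solution of the slicing problem \cite{kl}. To our knowledge this was the best available bound in terms of the depth. The constant in Theorem \ref{thm:main} is of order $e^{n}/\sqrt{n}$.

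The conjecture that simplices have the smallest symmetric part, going back to F\'ary and R\'edei \cite{fr}, predicts the rate $(2/e)^{n}$ in place of $2^{-n}$; see \cite{r} for a recent account. In its centered form it would give Theorem \ref{thm:main} up to a factor of order $\sqrt{n}$. We do not prove that conjecture. We prove this lattice consequence of it, with the exact constant.

The proof rests on a principle which also underlies \cite{o}. Suppose that the constant term of every adjoint section can be read off from its values on a finite set. Then Berndtsson's theorem prevents most sections of the line bundle from vanishing to high order on that set.

Applied to $K$ itself, this requires a set with about as many points as $K$ has interior lattice points. To discard the lattice points on the far side of the hyperplane, we apply it instead to the polytope of $k$-tuples of points of $K$ with sum zero. A nontrivial tuple with sum zero has a nonzero entry in every closed half-space. Hence a quadrature formula with $d(K)$ nodes, exact on one side of the hyperplane only, has a $k$-th tensor power which is exact on all tuples. The condition on the sum costs a factor which is subexponential in $k$, and this factor disappears when $k\rightarrow\infty$.

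\subsubsection*{Generalizations}

The polytope of tuples is centered for reasons of symmetry, whether or not $K$ is. The method therefore applies to an arbitrary interior lattice point, and Theorem \ref{thm:main} is a special case of the following comparison with a simplex. For $y\in[0,\infty)^{n}$ write $|y|=y_{1}+\dots+y_{n}$, and let $\Delta_{r}=\{y\in[0,\infty)^{n}:|y|\leq r\}$.

\begin{thm}\label{thm:general}
Let $K\subset\R^{n}$ be a convex body with $0$ in its interior. Put $d=d(K)$ and define $r$ by $\Vol(K)=dr^{n}/n!$. Then
\begin{equation}
\inf_{\xi\in\R^{n}}\int_{K}e^{\langle\xi,x\rangle}dx\leq d\,\inf_{s\geq0}\int_{\Delta_{r}}e^{s(n-|y|)}dy\leq d\,e^{n}.\label{eq:general}
\end{equation}
The first inequality is attained for all $n$, $d$ and $r\geq n+1$, and the constant $e^{n}$ is optimal.
\end{thm}

One consequence is that a lattice point can have few lattice points on one side of it only if it lies in a small cap.

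\begin{cor}\label{cor:cap}
Let $K\subset\R^{n}$ be a convex set, possibly unbounded, and let $z$ be an interior lattice point. Suppose that some closed half-space with $z$ on its boundary contains at most $d$ interior lattice points of $K$. Then some closed half-space with $z$ on its boundary meets $K$ in a set of volume at most $d\,e^{n}$. If $K$ is a closed pointed cone, the bound improves to $d\,n^{n}/n!$.
\end{cor}

The case $d=1$ covers all exposed vertices of the convex hull of the interior lattice points. For a simplicial cone, that case is equivalent to a familiar consequence of Minkowski's theorem on linear forms.

The extremal bodies in Theorem \ref{thm:main} form continuous families even for $d=1$ (see Section \ref{sub:sharp}), in contrast with \cite{l}. We do not classify them.

\subsubsection*{Acknowledgments}

The following ideas are borrowed. Bounding the volume through the average order of vanishing at a point is due to Fujita \cite{f}. Doing so at a point of the open torus, by means of Berndtsson's theorem, is the strategy of \cite{o}. Comparing the initial and final slopes of a log-convex extremal norm is the method of Berndtsson and Lempert \cite{bl}. We use balanced weights in place of a solution of the Monge-Amp\`ere equation. They are the toric case of Donaldson's anticanonically balanced metrics \cite{do}, whose relation to orders of vanishing is studied in \cite{rtz}. The new ingredients are the polytope of tuples and the one-sided quadrature.

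\subsection{Proof of the theorems}

Fix a convex body $K$ with $0$ in its interior and put $d=d(K)$. Let $\nu_{1}\leq\nu_{2}\leq\dots$ be the numbers $|\alpha|$, $\alpha\in\N^{n}$, where $\N=\{0,1,\dots\}$ and each $\alpha$ is repeated $d$ times. Thus, for integers $j\geq0$,
\begin{equation}
\#\{i:\nu_{i}<j\}=d\binom{n+j-1}{n}.\label{eq:nu}
\end{equation}

Both theorems follow from a discrete inequality of entropy type, proved in Section \ref{sub:entropy}. Let $m\geq1$ be an integer, and let $S\subset mK\cap\Z^{n}$ be a set with $N$ elements such that $0\in\inte\conv S$. Then, for every $s\geq0$,
\[
\mbox{(E)}\qquad\inf_{\xi\in\R^{n}}\sum_{u\in S}e^{\langle\xi,u\rangle}\leq\sum_{i=1}^{N}e^{s(mn-\nu_{i})}.
\]

Apply (E) to $S_{m}=mK\cap\Z^{n}$. This is allowed for large $m$, since $S_{m}$ then contains the vectors $\pm e_{i}$. Replace $s$ by $s/m$ and divide by $m^{n}$.

The left hand side becomes the infimum of the convex function
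\[
G_{m}(\xi)=m^{-n}\sum_{u\in S_{m}}e^{\langle\xi,u/m\rangle}.
\]
These Riemann sums converge locally uniformly to $G(\xi)=\int_{K}e^{\langle\xi,x\rangle}dx$. Since $0\in\inte K$, we have $G(\xi)\rightarrow\infty$ as $\xi\rightarrow\infty$. By convexity, the infima of the $G_{m}$ are therefore attained in a fixed ball for large $m$, and $\inf G_{m}\rightarrow\inf G$.

For the right hand side, put $N_{m}=\#S_{m}$ and $R_{m}=\nu_{N_{m}}$. By \eqref{eq:nu},
\[
d\binom{n+R_{m}-1}{n}<N_{m}\leq d\binom{n+R_{m}}{n}.
\]
Since $N_{m}/m^{n}\rightarrow\Vol(K)=dr^{n}/n!$, it follows that $R_{m}/m\rightarrow r$. The right hand side lies between the sums
\[
d\,m^{-n}\sum_{|\alpha|<R_{m}}e^{s(n-|\alpha|/m)}\quad\mbox{and}\quad d\,m^{-n}\sum_{|\alpha|\leq R_{m}}e^{s(n-|\alpha|/m)},
\]
and both converge to $d\int_{\Delta_{r}}e^{s(n-|y|)}dy$. This proves the first inequality in \eqref{eq:general}. The second follows by taking $s=1$ and enlarging $\Delta_{r}$ to $[0,\infty)^{n}$.

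Now suppose that $K$ is centered. By Jensen's inequality, the left hand side of \eqref{eq:general} equals $\Vol(K)=d\Vol(\Delta_{r})$. Hence
\[
\Vol(\Delta_{r})\leq\int_{\Delta_{r}}e^{s(n-|y|)}dy\qquad(s\geq0),
\]
with equality at $s=0$. The derivative of the integral at $s=0$ is therefore nonnegative. The mean value of $|y|$ on $\Delta_{r}$ is $nr/(n+1)$, so this says that $r\leq n+1$, which is the inequality of Theorem \ref{thm:main}. The assertions about sharpness are checked in Section \ref{sub:sharp}.

\subsection{\label{sub:entropy}Proof of the entropy inequality (E)}

We use the following inequality for orders of vanishing, proved in Section \ref{sub:vanishing}. Let $T\subset\Z^{D}$ be a finite set which spans $\R^{D}$ and satisfies $\sum_{u\in T}u=0$. Let $m\geq1$ and put $Q=\frac{1}{m}\conv T$. Suppose that a finite set $Z\subset(\C^{*})^{D}$ carries a quadrature formula for $Q$, meaning that there are $\gamma_{p}\in\C$ with
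\begin{equation}
\sum_{p\in Z}\gamma_{p}\,p^{y}=\begin{cases}
1, & y=0,\\
0, & y\in(\Z^{D}\cap\inte Q)\setminus\{0\}.
\end{cases}\label{eq:quadrature}
\end{equation}
Let $V$ be the span of the monomials $w^{u}$, $u\in T$. Let $V(\ell)\subset V$ be the subspace of Laurent polynomials vanishing to order at least $\ell$ at every point of $Z$. Then, for every integer $\ell\geq1$,
\[
\mbox{(V)}\qquad\ell\,\dim V(\ell)\leq mD\,\dim V.
\]

\medskip
\emph{The set of tuples.} Since $0\in\inte\conv S$, the infimum in (E) is attained at some $\xi_{0}$. Let $q^{*}$ be the probability vector on $S$ proportional to $e^{\langle\xi_{0},u\rangle}$. It has mean zero, and so its entropy $H(q^{*})=-\sum q_{u}^{*}\log q_{u}^{*}$ is the logarithm of the left hand side of (E).

The probability vectors with mean zero are cut out by linear equations with integer coefficients. Hence $q^{*}$ is a limit of such vectors with positive rational entries. It is enough to fix one of these, say $q$, and prove that
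\begin{equation}
e^{H(q)}\leq\sum_{i=1}^{N}e^{s(mn-\nu_{i})}.\label{eq:goal}
\end{equation}

Let $k\geq2$ be such that all the numbers $kq_{u}$ are integers. Let $T$ be the set of sequences $(u_{1},\dots,u_{k})\in S^{k}$ in which each $u\in S$ occurs exactly $kq_{u}$ times. By Stirling's formula,
\begin{equation}
\#T=e^{kH(q)+o(k)}\qquad(k\rightarrow\infty).\label{eq:types}
\end{equation}
Each sequence in $T$ has sum zero. We forget its last entry and thereby regard $T$ as a subset of $\Z^{D}=(\Z^{n})^{k-1}$, where $D=n(k-1)$. For any $y=(y_{1},\dots,y_{k-1})\in\R^{D}$ we write $y_{k}=-(y_{1}+\dots+y_{k-1})$.

The set $T$ satisfies the hypotheses of (V). Indeed, the average of $u_{j}$ over $T$ is $\sum q_{u}u=0$ for each $j$. Next, let $u\neq u'$ be in $S$ and let $j<k$. Some sequence in $T$ has $u$ in place $j$ and $u'$ in place $k$. Interchanging these two entries changes the corresponding point of $\Z^{D}$ by $u'-u$ in the $j$-th block, and not at all in the other blocks. The differences $u'-u$ span $\R^{n}$, so $T$ spans $\R^{D}$.

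For $1\leq j\leq k$, the linear map $y\mapsto y_{j}$ is surjective, hence open, and it sends $Q=\frac{1}{m}\conv T$ into $K$. Consequently
\begin{equation}
y\in\Z^{D}\cap\inte Q\quad\Longrightarrow\quad y_{1},\dots,y_{k}\in\Z^{n}\cap\inte K.\label{eq:interior}
\end{equation}

\medskip
\emph{The quadrature formula.} Choose $\eta$ such that
\[
A=\{v\in\Z^{n}\cap\inte K:\langle\eta,v\rangle\leq0\}
\]
has $d$ elements. The monomials $z^{v}$, $v\in A$, are linearly independent functions on $(\C^{*})^{n}$. So there are points $p_{1},\dots,p_{d}\in(\C^{*})^{n}$ for which the matrix $(p_{a}^{v})$ is invertible. We can then choose $c_{1},\dots,c_{d}\in\C$ so that the function
\[
F(v):=\sum_{a=1}^{d}c_{a}p_{a}^{v}\qquad(v\in\Z^{n})
\]
equals $1$ at $v=0$ and vanishes on $A\setminus\{0\}$. We have no control over $F$ outside $A$.

For $\mathbf{a}=(a_{1},\dots,a_{k})\in\{1,\dots,d\}^{k}$ put
\[
w(\mathbf{a})=(p_{a_{1}}/p_{a_{k}},\dots,p_{a_{k-1}}/p_{a_{k}})\in(\C^{*})^{D},
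\]
where the quotients are taken coordinatewise. Then $w(\mathbf{a})^{y}=\prod_{j=1}^{k}p_{a_{j}}^{y_{j}}$, and therefore
\begin{equation}
\sum_{\mathbf{a}}c_{a_{1}}\cdots c_{a_{k}}\,w(\mathbf{a})^{y}=F(y_{1})\cdots F(y_{k}).\label{eq:product}
\end{equation}
For $y=0$ this equals $1$.

Let $y$ be a nonzero lattice point of $\inte Q$. The vectors $y_{1},\dots,y_{k}$ have sum zero and are not all zero, so the nonzero ones cannot all satisfy $\langle\eta,y_{j}\rangle>0$. By \eqref{eq:interior}, one of them lies in $A\setminus\{0\}$, and then \eqref{eq:product} vanishes. Thus \eqref{eq:quadrature} holds for the set of all the points $w(\mathbf{a})$, namely
\[
Z=\bigcup_{b=1}^{d}(Z_{b})^{k-1},\qquad Z_{b}:=\{p_{1}/p_{b},\dots,p_{d}/p_{b}\}.
\]

We may now apply (V) with $\ell=mD+1$. Since $\dim V=\#T$, it gives
\begin{equation}
\codim_{V}V(mD+1)\geq\frac{\#T}{mD+1}.\label{eq:lower}
\end{equation}

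\medskip
\emph{Counting the vanishing conditions.} Let $W$ be the $N$-dimensional span of the monomials $z^{u}$, $u\in S$, so that $V\subset W^{\otimes(k-1)}$. Fix $b$, and let $W(j)\subset W$ consist of the elements vanishing to order at least $j$ at the $d$ points of $Z_{b}$. Counting Taylor coefficients and using \eqref{eq:nu}, we get
\[
\codim W(j)\leq\#\{i:\nu_{i}<j\}.
\]
In particular $\codim W(\nu_{i})<i$. A basis $f_{1},\dots,f_{N}$ of $W$ adapted to the decreasing filtration $W(j)$ can therefore be ordered so that $f_{i}\in W(\nu_{i})$ for all $i$.

The products $f_{i_{1}}(w_{1})\cdots f_{i_{k-1}}(w_{k-1})$ form a basis of $W^{\otimes(k-1)}$. Each of them vanishes to order at least $\nu_{i_{1}}+\dots+\nu_{i_{k-1}}$ at every point of $(Z_{b})^{k-1}$. Hence vanishing to order at least $mD+1$ on $(Z_{b})^{k-1}$ defines a subspace of $W^{\otimes(k-1)}$ of codimension at most
\[
\#\{(i_{1},\dots,i_{k-1}):\nu_{i_{1}}+\dots+\nu_{i_{k-1}}\leq mD\}\leq e^{smD}\Big(\sum_{i=1}^{N}e^{-s\nu_{i}}\Big)^{k-1}.
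\]
The space $V(mD+1)$ is the intersection of $V$ with these $d$ subspaces, one for each $b$. Combining this with \eqref{eq:lower} and $D=n(k-1)$ gives
\[
\#T\leq d\,(mD+1)\Big(\sum_{i=1}^{N}e^{s(mn-\nu_{i})}\Big)^{k-1}.
\]
Take $k$-th roots and let $k\rightarrow\infty$ with $m$ and $q$ fixed. By \eqref{eq:types} we obtain \eqref{eq:goal}, and hence (E).

\subsection{\label{sub:vanishing}Proof of the vanishing inequality (V)}

We use the following theorem of Berndtsson \cite{be}. Let $\Omega\subset\C^{D}$ be a pseudoconvex domain, let $\Psi$ be plurisubharmonic on $\Omega\times\C$, and let $\sigma$ be a measure with compact support in $\Omega$. Then the function
\begin{equation}
\tau\mapsto\log\sup\Big\{\Big|\int f\,d\sigma\Big|^{2}:\ f\in\mathcal{O}(\Omega),\ \int_{\Omega}|f|^{2}e^{-\Psi(\cdot,\tau)}d\lambda\leq1\Big\}\label{eq:berndtsson}
\end{equation}
is subharmonic, where $d\lambda$ is Lebesgue measure.

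On $\Omega=(\C^{*})^{D}$ write $w_{i}=e^{x_{i}/2+\sqrt{-1}\theta_{i}}$, so that $|w^{u}|^{2}=e^{\langle u,x\rangle}$. The invariant measure is
\[
d\rho=(2\pi)^{-D}dx\,d\theta=\pi^{-D}|w_{1}\cdots w_{D}|^{-2}d\lambda.
\]
Put $M=\#T$. The hypotheses on $T$ imply that $0\in\inte Q$.

\medskip
\emph{Balanced weights.} For $a\in\R^{T}$ let
\[
B_{a}(x)=\sum_{u\in T}e^{a_{u}+\langle u,x\rangle},\qquad J(a)=\int_{\R^{D}}B_{a}(x)^{-1/m}dx.
\]
The function $\frac{1}{m}\log B_{a}$ differs from the support function of $Q$ by a bounded function, locally uniformly in $a$. Hence $J$ is finite and smooth.

We claim that $J$ attains its maximum on the hyperplane $\sum a_{u}=0$. Adding a vector $(\langle u,\xi\rangle)_{u\in T}$ to $a$ preserves this hyperplane, and it preserves $J$ by translation of $x$. So we may assume that $a$ is orthogonal to all such vectors. The vector $L=(a_{u}+\langle u,x\rangle)_{u\in T}$ has coordinate sum zero, and therefore $\max_{u}L_{u}\geq\|L\|/(2M)$ in the Euclidean norm. Moreover $\|L\|^{2}=\|a\|^{2}+\sum_{u}\langle u,x\rangle^{2}$. Since $T$ spans $\R^{D}$, it follows that
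\[
\log B_{a}(x)\geq c(\|a\|+\|x\|)
\]
for a constant $c>0$. Thus $J(a)\rightarrow0$ as $\|a\|\rightarrow\infty$ in this subspace, which proves the claim.

Fix a maximizer $a$ and write $B=B_{a}$. Let $\mu$ be the probability measure $B^{-1/m}d\rho/J(a)$ on $\Omega$. At the maximizer the partial derivatives $\partial J/\partial a_{u}$ are all equal. This says that the integrals $\int e^{a_{u}+\langle u,x\rangle}B^{-1}d\mu$ are all equal. Their sum is $1$, so each of them is $1/M$.

Give $V$ the inner product for which the monomials $e^{a_{u}/2}w^{u}$ are orthonormal. Then $B$ is the sum of the squared moduli of any orthonormal basis. Distinct monomials are orthogonal with respect to $B^{-1}d\mu$, so
\begin{equation}
\int|g|^{2}B^{-1}d\mu=\|g\|^{2}/M\qquad(g\in V).\label{eq:balanced}
\end{equation}

\medskip
\emph{A family of weights.} Choose an orthonormal basis $g_{1},\dots,g_{M}$ of $V$ whose first $M'=\dim V(\ell)$ elements span $V(\ell)$. Put $B'=\sum_{j\leq M'}|g_{j}|^{2}$ and $B''=B-B'$, and define
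\[
\psi_{t}=\frac{1}{m}\log\big(e^{\ell t}B'+B''\big)\qquad(t\in\R).
\]
The expression in parentheses is a positive sum of squared moduli of functions holomorphic in $(w,\tau)$, where $t=\operatorname{Re}\tau$. So $\psi_{\operatorname{Re}\tau}(w)$ is smooth and plurisubharmonic on $\Omega\times\C$. Also $0\leq\partial_{t}\psi_{t}\leq\ell/m$, so that $\psi_{t}-\psi_{0}$ is bounded for each $t$.

Write $\|f\|_{t}^{2}=\int_{\Omega}|f|^{2}e^{-\psi_{t}}d\rho$. If $f=\sum f_{y}w^{y}$ is holomorphic on $\Omega$, Parseval's formula gives
\[
\|f\|_{0}^{2}=\sum_{y\in\Z^{D}}|f_{y}|^{2}\int_{\R^{D}}e^{\langle y,x\rangle}B(x)^{-1/m}dx.
\]
The last integral is finite precisely when $y\in\inte Q$. Hence, for every $t$, the holomorphic functions with $\|f\|_{t}<\infty$ are the Laurent polynomials with exponents in $\inte Q$. By \eqref{eq:quadrature}, all of them satisfy
\begin{equation}
f_{0}=\sum_{p\in Z}\gamma_{p}f(p).\label{eq:constant}
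\end{equation}

Let
\[
\Phi(t)=\log\min\{\|f\|_{t}^{2}:\ f\in\mathcal{O}(\Omega),\ f_{0}=1\}.
\]
The constant term $f_{0}$ is the integral of $f$ against the Haar measure $\sigma$ of the unit torus. Apply Berndtsson's theorem with $\Psi=\psi_{\operatorname{Re}\tau}+\sum_{i}\log|w_{i}|^{2}$. Up to an additive constant, the function \eqref{eq:berndtsson} is then $-\Phi(\operatorname{Re}\tau)$. Therefore $\Phi$ is concave.

\medskip
\emph{The initial slope.} Taking $f=1$ shows that $\Phi(t)\leq\log\int e^{-\psi_{t}}d\rho$. Equality holds at $t=0$ by Parseval's formula. By \eqref{eq:balanced}, the derivative of the right hand side at $t=0$ is
\[
-\int\partial_{t}\psi_{t}\big|_{t=0}\,d\mu=-\frac{\ell}{m}\int\frac{B'}{B}\,d\mu=-\frac{\ell M'}{mM}.
\]
This bounds the right derivative of $\Phi$ at $0$ from above. By concavity,
\begin{equation}
\Phi(t)\leq\Phi(0)-\frac{\ell M'}{mM}\,t\qquad(t\geq0).\label{eq:upper}
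\end{equation}

\medskip
\emph{The final slope.} In this paragraph the positive constants $c$, $C$ and $\epsilon$ do not depend on $t$ or $f$. Choose $\epsilon$ so that the closed balls of radius $\epsilon$ around the points $p\in Z$ lie in $\Omega$. On these balls $B'\leq C\|w-p\|^{2\ell}$, by the definition of $V(\ell)$. Hence, for $t\geq0$, we have $\psi_{t}\leq C$ on the ball $\|w-p\|\leq\epsilon e^{-t/2}$. The volume of this ball is a constant times $e^{-Dt}$, so the submean inequality gives
\[
\|f\|_{t}^{2}\geq c\,e^{-Dt}|f(p)|^{2}\qquad(p\in Z).
\]
If $f_{0}=1$ and $\|f\|_{t}<\infty$, then \eqref{eq:constant} forces $\max_{p\in Z}|f(p)|\geq c$. Thus $\Phi(t)\geq-Dt-C$ for $t\geq0$. Comparing with \eqref{eq:upper} as $t\rightarrow\infty$, we get $\ell M'\leq mDM$, which is (V).

\subsection{\label{sub:sharp}Sharpness and proof of the corollaries}

For $d\geq1$ and $r\geq n+1$, let $K_{d,r}$ be the image of $\Delta_{r}$ under the map
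\[
y\mapsto\big(d(y_{1}-1),\,y_{2}-1,\dots,y_{n}-1\big).
\]
Its volume is $dr^{n}/n!$, and it is centered when $r=n+1$. Its interior lattice points satisfy $x_{1}\geq1-d$ and $x_{2},\dots,x_{n}\geq0$. If such a point also satisfies $x_{1}/d+x_{2}+\dots+x_{n}\leq0$, then $x_{2}=\dots=x_{n}=0$ and $1-d\leq x_{1}\leq0$. Hence $d(K_{d,r})\leq d$.

The inequality of Theorem \ref{thm:main} gives $d(K_{d,n+1})\geq d$, and $K_{d,r}\supset K_{d,n+1}$. So $d(K_{d,r})=d$, and $K_{d,n+1}$ attains equality in Theorem \ref{thm:main}.

For $K_{d,r}$, the left hand side of \eqref{eq:general} is
\[
d\,\inf_{\zeta\in\R^{n}}\int_{\Delta_{r}}e^{\sum\zeta_{i}(y_{i}-1)}dy.
\]
By convexity and permutation symmetry, the infimum is attained at some $\zeta=(-s,\dots,-s)$. Here $s\geq0$, because the mean of $|y|$ on $\Delta_{r}$ is at least $n$. So the first inequality in \eqref{eq:general} is an equality. As $r\rightarrow\infty$, the common value tends to $d\inf_{s>0}e^{sn}s^{-n}=d\,e^{n}$. This completes the proofs of Theorems \ref{thm:main} and \ref{thm:general}.

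There are further extremal bodies. Let $U$ be any real upper triangular matrix with ones on the diagonal, and let $K=U^{-1}K_{1,n+1}$. Suppose that $y\neq0$ is an interior lattice point of $K$, with last nonzero coordinate $y_{i}$. Then $y_{i}=(Uy)_{i}>-1$, so $y_{i}\geq1$. The finitely many such points thus lie in an open half-space. Hence $d(K)=1$, and $K$ also attains equality in Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:hull}]
If the origin is not in the convex hull of the other interior lattice points, a hyperplane separates it strictly from them, and $d(K)=1$. This gives (1). For (2), take a hyperplane through the origin which contains none of the other $G-1$ points. One of its sides contains at most half of them, so $d(K)\leq(G+1)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cap}]
For $R\geq1$ let $K_{R}$ be the intersection of $\overline{K}-z$ with the closed ball of radius $R$ around the origin. Then $d(K_{R})\leq d$. By Theorem \ref{thm:general} there is $\xi_{R}$ with $\int_{K_{R}}e^{\langle\xi_{R},x\rangle}dx\leq d\,e^{n}$. The same bound holds for the integral over $K_{1}$, which is a neighborhood of the origin, so the vectors $\xi_{R}$ stay bounded. By Fatou's lemma, a limit point $\xi$ satisfies
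\begin{equation}
\int_{K}e^{\langle\xi,x-z\rangle}dx\leq d\,e^{n}.\label{eq:cap}
\end{equation}
The part of $K$ where $\langle\xi,x-z\rangle\geq0$ thus has volume at most $d\,e^{n}$. (If $\xi=0$, any half-space will do.)

Now let $K$ be a closed pointed cone, with its apex at a point $x_{0}$. The finiteness of the integral in \eqref{eq:cap} forces $\ell(x):=-\langle\xi,x-x_{0}\rangle$ to be positive on $K\setminus\{x_{0}\}$. Put $t=\ell(z)$. By homogeneity and \eqref{eq:cap},
\[
\Vol\big(K\cap\{\ell\leq t\}\big)=\frac{t^{n}}{n!}\int_{K}e^{-\ell}dx\leq\frac{t^{n}e^{-t}}{n!}\,d\,e^{n}\leq d\,\frac{n^{n}}{n!}.\qedhere
\]
\end{proof}

\end{document}
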